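\documentclass[10pt]{article}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}

\newcommand{\HH}{\mathbb H}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RP}{\mathbb{RP}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\sign}{sign}

\title{Right-angled polyhedra and hyperbolic orbifold structures on $4$--manifolds.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that every closed PL $4$--manifold is the underlying space of a hyperbolic orbifold, answering a question of Gromov in dimension $4$. All of these orbifolds are finite covers of a single one, built from the right-angled $120$--cell and one of its symmetries.
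\end{abstract}

\section{Introduction}

A group of hyperbolic isometries may contain torsion and still have a manifold as its quotient. Every closed surface is such a quotient of $\HH^2$. Hilden, Lozano, Montesinos and Whitten \cite{HLMW} found one lattice whose finite index subgroups give all closed orientable $3$--manifolds as quotients of $\HH^3$. Gromov \cite{Gromov} asked what happens in higher dimensions (see also \cite{PP}).

\begin{question} \label{Q:Gromov}
Is every closed smooth $d$--manifold PL homeomorphic to $\Gamma\backslash\HH^d$ for some discrete group of isometries $\Gamma$?
\end{question}

For $d=4$, Panov and Petrunin \cite{PP} realized every finitely presented group as the fundamental group of a quotient of $\HH^4$. Stover \cite{Stover} recently realized the complex projective plane, which was the first symplectic example. We know of no earlier result covering all $4$--manifolds, even the simply connected ones.

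Here we answer Question~\ref{Q:Gromov} for $d=4$. Let $Q\subset\HH^4$ be the regular right-angled $120$--cell, and let $W$ be the group generated by the reflections in its facets. Choose a symmetry $\iota$ of $Q$ that fixes a vertex and permutes the four facets at that vertex by two disjoint transpositions. It is a rotation through $\pi$ about a plane. Set
\[ G=W\rtimes\langle\iota\rangle . \]
This is a cocompact lattice, of index $7200$ in the Coxeter group $[5,3,3,4]$.

\begin{theorem} \label{T:main}
Every closed, connected PL $4$--manifold is PL homeomorphic to $\Gamma\backslash\HH^4$ for some finite index subgroup $\Gamma\leq G$.
\end{theorem}

The PL and smooth classifications agree in dimension $4$. So the theorem applies to every compact complex surface, and separately to each smooth structure on a closed topological $4$--manifold. Passing to a torsion-free normal subgroup of finite index in $\Gamma$ gives the following.

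\begin{corollary}
Every closed, connected smooth $4$--manifold is PL homeomorphic to the quotient of a closed hyperbolic $4$--manifold by a finite group of isometries.
\end{corollary}

The rotation $\iota$ cannot be omitted.

\begin{proposition} \label{P:signature}
If $\Gamma\leq W$ has finite index and $\Gamma\backslash\HH^4$ is a closed orientable manifold, then its signature is zero.
\end{proposition}

Our method needs compact right-angled polyhedra, which do not exist in $\HH^d$ for $d\geq5$. It says nothing about Question~\ref{Q:Gromov} in those dimensions.

\subsection{Large polyhedra}

The starting point is an idea of Lakeland and Leininger \cite{LL}. Following Scott \cite{Scott} and Agol--Long--Reid \cite{ALR}, they enlarge a right-angled polyhedron inside its own tiling. When the new polyhedron is large, each of its facets is small enough to be sent into one facet of a given target polyhedron. Adjacent facets then receive commuting reflections, and this defines a homomorphism of reflection groups and a map of degree one between orbifolds. Gaifullin \cite{Gaifullin} used large polyhedra in a related way to construct maps of nonzero degree.

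We make two changes. First, we control the topology of the set of facets with a given image, so that the map of degree one can be replaced by a homeomorphism. Second, we replace the target reflections by involutions of a finite set. These are instructions for gluing copies of a ball along their boundaries. The outcome is a criterion (Theorem~\ref{T:criterion}). Roughly, it says that a $4$--manifold which can be folded onto a ball is a quotient of $\HH^4$.

\subsection{Branched covers}

To verify the criterion we use the following description of $4$--manifolds. A branched cover is \emph{simple} if the monodromy of each meridian is a transposition.

\begin{theorem} \label{T:covers}
Let $N$ be a closed, connected PL $4$--manifold.
\begin{enumerate}
\item \textup{(Iori--Piergallini \cite{IP})} If $N$ is orientable, it is a simple cover of $S^4$ branched over a locally flat embedded PL surface.
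\item \textup{(Bais--Piergallini--Zuddas \cite{BPZ})} If $N$ is nonorientable, it is a simple cover of $\RP^4$ branched over a locally flat embedded PL surface.
\end{enumerate}
\end{theorem}

The second statement is from a recent preprint, and is used only for nonorientable $N$. As in \cite{HLMW}, the plan is to put the branch set inside the singular set of an orbifold. The difficulty is that the branch surface can be knotted in any way and can have nonzero normal Euler number. We deal with the knotting by a local modification that lets a surface pass from one mirror of a folding to another. We deal with the Euler number by using $\iota$.

\medskip

\noindent{\bf Plan of the paper.} Section~\ref{S:foldings} defines foldings and gives the operations on them that we need. In Section~\ref{S:polyhedra} we construct large right-angled polyhedra and prove the criterion. In Section~\ref{S:surfaces} we place an arbitrary surface in the mirrors of a folding, and deduce Theorem~\ref{T:main}.

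We work in the PL category, and use regular neighborhoods, collars and general position as in \cite{RS}. We also use the fact that every PL involution of a ball of dimension at most $3$ is conjugate to a linear one \cite{Livesay,Waldhausen}. \emph{Acyclic} means having the integral homology of a point.

\section{Foldings} \label{S:foldings}

\subsection{Gluing data} \label{S:gluing}

Let $B$ be an $n$--ball. \emph{Gluing data} on $B$ consist of a finite set $Y$, a triangulation of $\partial B$, and an involution $\tau_\Delta$ of $Y$ for each $(n-1)$--simplex $\Delta$. We regard $\tau$ as a coloring of $\partial B$ by involutions, and subdivide freely. The \emph{walls} are the points of $\partial B$ near which $\tau$ is not constant. As in the basic construction for reflection groups \cite{Davis}, set
\[ M(\tau)=(Y\times B)/\!\sim, \qquad (y,p)\sim(\tau_\Delta y,p)\ \text{ for } p\in\Delta, \]
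and let $f\colon M(\tau)\to B$ be the projection. The copies of $B$ are the \emph{chambers}.

Let $A_k\cong(\ZZ/2)^k$ act on $\RR^n$ by changing the signs of $x_1,\dots,x_k$. A point $x\in M(\tau)$ is \emph{standard} if it is the origin of a chart $\RR^n$ in which the fibers of $f$ are the orbits of some $A_k$. The hyperplanes $\{x_i=0\}$ with $i\leq k$ are the \emph{mirrors} at $x$. If every point is standard, we call $f$ a \emph{folding}.

Conversely, suppose a compact polyhedron maps to $B$, and the map is locally modeled on maps $\RR^n/H\to\RR^n/A_k$ with $H\leq A_k$ and with image open in $B$. Then it comes from gluing data. Indeed, it is a trivial covering over the interior of $B$, and we take $Y$ to be the set of sheets.

Whether $x$ is standard depends only on the gluing data near $p=f(x)$. For $n=4$ and $p\in\partial B$, it is standard exactly when the following hold.
\begin{itemize}
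\item The distinct permutations that the $\tau_\Delta$ with $p\in\Delta$ induce on the chambers containing $x$ form a basis of a group $(\ZZ/2)^k$ acting simply transitively.
\item The resulting partition of a small sphere about $p$ in $\partial B$ into $k$ regions is the whole sphere, two hemispheres, three lunes, or the four faces of a tetrahedron.
\end{itemize}
In particular, if all points over $p$ are standard, then the $\tau_\Delta$ with $p\in\Delta$ commute.

Now let $\iota$ act on $B$ as a rotation through $\pi$. Its fixed set, which has codimension two, is the \emph{axis}. Gluing data are \emph{symmetric} if $\iota$ also acts on $Y$ and $\tau_{\iota\Delta}=\iota\tau_\Delta\iota$. Equivalently, $\iota$ acts on $M(\tau)$ and commutes with $f$.

\subsection{Recoloring}

The first operation changes the gluing data without changing the space.

\begin{lemma} \label{L:recolor}
Let $n=4$. Let $P$ be a point or an arc in a closed $3$--ball of $\partial B$ on whose interior $\tau$ has the constant value $s$. Assume that all points over $P$ are standard. Let $\tau'$ be equal to $s$ on a small regular neighborhood $R$ of $P$ in $\partial B$, and equal to $\tau$ elsewhere. Then $M(\tau')\cong M(\tau)$, by a homeomorphism that is the natural identification away from a small neighborhood of $f^{-1}(P)$.

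If the data are symmetric, $P$ is a point of the axis and $s\iota=\iota s$, then the homeomorphism can be chosen to commute with $\iota$.
\end{lemma}

\begin{proof}
Let $\hat R$ be a derived neighborhood of $P$ in $B$ with $\hat R\cap\partial B=R$, and let $V=f^{-1}(\hat R)$. The involution $s$ commutes with every $\tau_\Delta$ for which $\Delta$ meets $P$. So it acts on a neighborhood of $V$. It fixes $f^{-1}(P)$, and in each standard chart along this set it is a coordinate reflection.

The closure of $B-\hat R$ is homeomorphic to $B$ by a map that is the identity on $\partial B-R$ and away from $\hat R$. It follows that $M(\tau')$ is obtained from $M(\tau)$ by deleting the interior of $V$ and identifying $x$ with $sx$ on $\partial V$.

The quotient $V/s$ is a regular neighborhood of a polyhedron that lies in the boundary of a manifold. It is therefore $Z\times[0,1]$, where $Z$ is the fixed set of $s$ in $V$. Hence $V\cong Z\times[-1,1]$, with $s$ reversing the interval. Thus $V$ is the mapping cylinder of $\partial V\to\partial V/s$, and $M(\tau')\cong M(\tau)$.

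In the symmetric case, take $\hat R$ invariant. The components of $V$ are cones on $3$--spheres, and only an invariant component needs comment. There $\iota$ acts linearly on the $3$--ball $\partial V/s$. So $s$ and $\iota$ act linearly on the component, and the product structure can be taken invariant.
\end{proof}

\subsection{Branched covers, products and sums} \label{S:operations}

Let $f\colon M\to B$ be a folding. A subset of codimension two is \emph{straight} at a point if it is $\{x_1=x_n=0\}$ in a standard chart with $1\leq k<n$. It \emph{turns} at the point if it is
\[ \{x_n=0,\ x_1x_2=0,\ x_1\geq0,\ x_2\geq0\} \]
in a standard chart with $2\leq k<n$. A hypersurface is \emph{orthogonal} to the mirrors if it is locally $\{x_n=0\}$ in standard charts with $k<n$.

Suppose $n=3$ and a circle is straight or turns at each of its points. Thickening it in the $x_3$--direction, inside the mirrors, gives its \emph{band}. This is an annulus or a M\"obius band.

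\begin{lemma} \label{L:branched}
Suppose $q\colon N\to M$ is branched over a straight submanifold $F$, with local degree at most $2$. Then $f\circ q$ is a folding. Its walls lie in the union of $f(F)$ and the walls of $f$.
\end{lemma}

\begin{proof}
Precompose $(x_1,x_n)\mapsto(|x_1|,x_n)$ with the double cover of the plane branched at the origin. The fibers of the composition are the orbits of a copy of $A_2$. The other coordinates are not affected.
\end{proof}

\noindent{\bf Products.} If $g\colon M\to B$ is a folding and $T$ is a positive integer, consider
\[ M\times[0,T]\to B\times[0,1],\qquad (x,t)\mapsto\big(g(x),\dist(t,2\ZZ)\big). \]
Let $\rho$ be an involution of $M$ with $g\rho=g$. Assume that near each fixed point, if there are any, $\rho$ is the reflection in a mirror. We \emph{close} an end of $M\times[0,T]$ by identifying $x$ with $\rho x$ in that end. Closing both ends gives a folding. At a point that is not fixed, the end becomes a new mirror. At a fixed point, the half-plane with coordinates $(x_1,t)$ becomes a plane containing one mirror. Closing an end of $S^n\times[0,T]$ by a linear reflection has the same effect as attaching a ball.

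\medskip

\noindent{\bf Sums.} Let $f_i\colon M_i\to B$, $i=1,2$, be foldings. Suppose an open set of $M_1$ is identified with an open set of $M_2$, compatibly with the $f_i$. In this set, let $U$ be a compact, two-sided, codimension zero piece of a mirror. Assume that $\partial U$ is straight. Cut each $M_i$ along $U$, so that it acquires the double of $U$ as boundary, and glue the two boundaries by the identity.

The result is again folded. Along $\partial U$, the local model is the one in Lemma~\ref{L:branched}. The only new walls are in $f_1(\partial U)$.

We mainly need the case $n=3$, with coordinates $(r,w,t)$ about a point and $U=\{t=0,\ |r|,|w|\leq\epsilon\}$. The mirrors at the point are $t=0$ and possibly $r=0$. The result is the connected sum $M_1\#M_2$. Suppose circles $c_i\subset M_i$ agree in the chart, where they have one of the forms
\[ \{w=t=0\} \qquad\text{or}\qquad \{w=0,\ rt=0,\ r\geq0,\ t\geq0\}, \]
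the second one only if $r=0$ is a mirror. Delete their parts in $U$ and join the remaining ends. This gives the connected sum $c_1\#c_2$.

\emph{In both cases $c_1\#c_2$ is straight at the two points where it crosses the double of $U$.} Indeed, across $\partial U$ the mirror $t=0$ of $M_1$ continues into the mirror $t=0$ of $M_2$. Across the interior of $U$, the same holds for $r=0$. The bands are joined in the $w$--direction. So the band of $c_1\#c_2$ is an annulus if the bands of $c_1$ and $c_2$ are.

\section{Large right-angled polyhedra} \label{S:polyhedra}

In this section $B$ is a $4$--ball with the rotation $\iota$. A \emph{tetrahedral ball} is an invariant $3$--ball in $\partial B$, divided into four cells, that is equivariantly homeomorphic to the following model. Take a regular tetrahedron, divide it into the cones from its center over its four faces, and let $\iota$ act as a double transposition.

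\begin{theorem} \label{T:criterion}
Let $\tau$ be symmetric gluing data on $B$, and let $C_+,C_-\subset\partial B$ be disjoint tetrahedral balls. Assume that
\begin{enumerate}
\item $\tau$ is constant on each of the eight cells, and the four involutions belonging to each ball commute;
\item every point of $M(\tau)$ is standard, except possibly points over the centers of $C_\pm$;
\item outside $C_+\cup C_-$, the walls meet the axis in finitely many points.
\end{enumerate}
If $M(\tau)/\iota$ is connected, then it is PL homeomorphic to $\Gamma\backslash\HH^4$ for a finite index subgroup $\Gamma\leq G$.
\end{theorem}

\subsection{Acyclic maps}

The \emph{nerve} of a compact right-angled polyhedron in $\HH^4$ is the triangulated $3$--sphere dual to its boundary. It is flag, and every $4$--cycle in it has a diagonal; see \cite{Davis}. Links of simplices inherit both properties. We write $K[V]$ for the full subcomplex of $K$ on a set of vertices $V$, and $N(u)$ for the set of vertices adjacent to $u$. The condition on $4$--cycles has the following consequence.
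\begin{equation} \label{E:nested}
\begin{minipage}{0.85\textwidth}
If $u,v$ are adjacent vertices outside a simplex $\sigma$, then one of the sets $\sigma\cap N(u)$ and $\sigma\cap N(v)$ contains the other.
\end{minipage}
\end{equation}

\begin{lemma} \label{L:complement}
Let $J$ be a flag triangulation of a sphere in which every $4$--cycle has a diagonal, and let $\sigma$ be a nonempty simplex. Let $V$ be a set of vertices disjoint from $\sigma$. Assume that $V$ contains every vertex outside $\sigma$ that is adjacent to no vertex of $\sigma$. Then $J[V]$ is acyclic.
\end{lemma}

\begin{proof}
Let $Z$ be the full subcomplex on the remaining vertices. By \eqref{E:nested}, each simplex of $Z$ lies in the star of some vertex of $\sigma$. So the stars in $Z$ of the vertices of $\sigma$ cover $Z$. Since $J$ is flag, every intersection of these stars is a cone. Hence $Z$ is contractible. Its complement deformation retracts to $J[V]$, and Alexander duality finishes the proof.
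\end{proof}

Call a simplicial map \emph{acyclic} if the preimage of every point is acyclic. By the Vietoris--Begle theorem, a composition of acyclic maps is acyclic.

It is enough to check that the preimage of every closed simplex $\sigma$ is acyclic. For then $\varphi^{-1}(\partial\sigma)$ has the homology of $\partial\sigma$, by Mayer--Vietoris, and for an interior point $x$ of $\sigma$ we have
\[ H_*\big(\varphi^{-1}\sigma,\varphi^{-1}\partial\sigma\big)\cong H_{*-\dim\sigma}\big(\varphi^{-1}x\big). \]

A \emph{simple ball structure} on $S^3$ is a cover by $3$--balls with the following property. Each nonempty intersection of $j$ of them is a $(4-j)$--ball, and its boundary is the union of the smaller intersections that it contains.

\begin{lemma} \label{L:merge}
Let $K$ be the nerve of a polyhedron $P$ as above, and let $\varphi\colon K\to J$ be an acyclic map onto a triangulated $3$--sphere. For each vertex of $J$, take the union of the facets of $P$ that are sent to it. These unions form a simple ball structure on $\partial P$ with nerve $J$.
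\end{lemma}

\begin{proof}
The intersection corresponding to a simplex $\sigma$ of $J$ is the preimage of the dual cell of $\sigma$. By Cohen \cite[\S5]{Cohen}, it is a manifold of dimension $3-\dim\sigma$ with the required boundary, and it deformation retracts to the preimage of a point. So it is acyclic. A compact acyclic manifold of dimension at most $2$ is a ball. A compact acyclic $3$--manifold in $S^3$ is bounded by a sphere, and is a ball by Alexander's theorem.
\end{proof}

\subsection{Enlargements}

For a set $I$ of vertices of $K$, let $K'_I$ be obtained by subdividing $K[I]$ barycentrically and extending by joins. Its simplices are the sets
\[ \{\sigma_0<\dots<\sigma_k\}\cup\nu, \]
where the $\sigma_i$ are nonempty simplices of $K[I]$, the simplex $\nu$ is disjoint from $I$, and $\sigma_k\cup\nu\in K$. The chain or $\nu$ may be empty.

Let $P$ be a compact right-angled polyhedron with nerve $K$. We identify a vertex of $K$ with the reflection in the corresponding facet. For a simplex $\sigma$, let $w_\sigma$ be the product of its vertices. Set
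\[ P_I=\bigcup_{\sigma\in K[I]}w_\sigma P, \]
where the empty simplex is included.

\begin{lemma} \label{L:enlarge}
The set $P_I$ is a compact right-angled polyhedron, and there is an acyclic map from its nerve to $K'_I$. This map commutes with the symmetries of $P$ that preserve $I$.
\end{lemma}

\begin{proof}
The facet $u$ of the tile $w_\kappa P$ is shared with another tile of $P_I$ exactly when $u\in I$ and $\kappa\cup\{u\}\in K$. Call it \emph{inner} in this case, and \emph{outer} otherwise. If two adjacent facets $u,v$ are inner, then $w_\kappa uvP$ is also a tile of $P_I$, because $K$ is flag. So $P_I$ has no reflex dihedral angles. It is therefore a convex right-angled polyhedron.

An outer facet $u$ of $w_\kappa P$ lies in the hyperplane of the reflection $w_\sigma uw_\sigma$, where $\sigma=\kappa-N(u)$. This word is reduced, and the reflection determines the pair $(\sigma,u)$. So these pairs index the facets of $P_I$. The simplices of the nerve are the sets
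\[ \{(\kappa-N(u),u)\mid u\in\mu\}, \]
where $\mu\in K$ consists of outer facets of $w_\kappa P$. We say that such a simplex is \emph{seen in} $w_\kappa P$.

Define $\varphi(\sigma,u)=\sigma$ if $\sigma\neq\emptyset$, and $\varphi(\emptyset,u)=u$. In the second case $u\notin I$. By \eqref{E:nested}, $\varphi$ is a simplicial map to $K'_I$.

Let $E_k$ be the preimage of the closed simplex $\{\sigma_0<\dots<\sigma_k\}\cup\nu$. We show by induction on $k$ that it is acyclic. The preimage $E_{-1}$ of $\nu$ is a copy of $\nu$.

Let $k\geq0$ and put $\sigma=\sigma_k$. Take a simplex of $E_k$ that has a vertex mapping to $\sigma$, and suppose it is seen in $w_\kappa P$. Every vertex of $\kappa-\sigma$ is adjacent to all of $\mu$. So the simplex is also seen in $w_\sigma P$. It follows that $E_k=E_{k-1}\cup K[V]$, where $K[V]$ is seen in $w_\sigma P$ and
\[ V=\nu\cup\big\{u\notin\sigma\mid \sigma-N(u)\in\{\sigma_0,\dots,\sigma_k\}\big\}. \]
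By Lemma~\ref{L:complement}, $K[V]$ is acyclic. If $k=0$, then $E_0=K[V]$.

If $k>0$, then $E_{k-1}\cap K[V]=K[V']$, where $V'$ is obtained from $V$ by deleting the $u$ with $\sigma-N(u)=\sigma$. The set $V'$ lies in the link $J$ of $\sigma-\sigma_{k-1}$, which is a full subcomplex. It satisfies the hypotheses of Lemma~\ref{L:complement} for $J$ and $\sigma_{k-1}$. So $K[V']$ is acyclic, and by Mayer--Vietoris so is $E_k$.
\end{proof}

From now on, $K$ is the nerve of the $120$--cell $Q$, that is, the boundary of the $600$--cell. The rotation $\iota$ fixes two opposite vertices of $Q$. They correspond to two opposite tetrahedra $\theta_\pm$ of $K$, whose eight vertices we call \emph{special}. Let $I$ be the set of all other vertices. Put $K^{(0)}=K$, and obtain $K^{(r+1)}$ from $K^{(r)}$ by the subdivision above, taken with respect to all nonspecial vertices.

\begin{proposition} \label{P:large}
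For each $r$ there is an $\iota$--invariant right-angled polyhedron $Q_r$, which is a union of finitely many $W$--translates of $Q$, with the following property. Its facets can be grouped into an $\iota$--invariant simple ball structure whose nerve is equivariantly isomorphic to $K^{(r)}$.
\end{proposition}

\begin{proof}
By Lemma~\ref{L:merge}, it suffices to find $Q_r$ and an equivariant acyclic map $\varphi_r$ from its nerve $K_r$ to $K^{(r)}$. Start with $Q_0=Q$. Given $\varphi_r$, let $I_r$ be the set of vertices with nonspecial image, and set $Q_{r+1}=(Q_r)_{I_r}$.

The map $\varphi_r$ induces a simplicial map $(K_r)'_{I_r}\to K^{(r+1)}$. If the new vertices upstairs are placed over those downstairs, this is the same continuous map as $\varphi_r$. So it is acyclic. Compose it with the map of Lemma~\ref{L:enlarge}.
\end{proof}

\subsection{Proof of Theorem~\ref{T:criterion}}

We recolor $\partial B$ until $\tau$ is constant on the cells of a simple ball structure with nerve $K^{(r+1)}$, for some $r$.

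\medskip

\noindent{\bf The complement of the two balls.} For a special vertex $a$, let $D_a$ be the intersection of the link of $a$ with $K[I]$. This is an icosahedron with the open stars of three mutually adjacent vertices removed, so it is a disk. The four disks belonging to $\theta_\pm$ meet in pairs along arcs, and in triples at points. So they form a sphere, divided like the boundary of a tetrahedron. The two spheres bound disjoint invariant balls about $\theta_\pm$, and $K[I]$ is the region between them.

Let $X$ be the closure of $\partial B-(C_+\cup C_-)$. Its boundary is also divided into eight disks. We claim that there is an equivariant homeomorphism $X\cong K[I]$ matching the disks.

Both quotients by $\iota$ are obtained from the pair ($S^3$, unknot) by removing two trivial ball pairs. So both are products ($S^2$, two points)$\,\times[0,1]$. The pattern on each end has symmetries that realize both permutations of the two points, each with either orientation. Moreover, an orientation preserving homeomorphism of $S^2$ fixing two points is isotopic to the identity relative to them. So the patterns can be matched at both ends at once, and the claim follows by lifting.

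Identify $X$ with $K[I]$. Any finitely many subpolyhedra of a finite complex are subcomplexes of some iterated derived subdivision \cite[Chapter~1]{Zeeman}. We apply this to the quotient by $\iota$ of the second barycentric subdivision of $K[I]$. We obtain an invariant $r$th derived subdivision $T$ of $K[I]$ in which the walls and the axis meet $X$ in subcomplexes. Every invariant simplex of $T$ lies in the axis. By (3), $\tau$ is constant near each open edge of $T$ in the axis, and its value there commutes with $\iota$.

\medskip

\noindent{\bf Thickening.} For each simplex $\sigma$ of $T$ we construct a handle $h(\sigma)\subset\partial B$. Its color will be the value of $\tau$ on some tetrahedron of $T$ containing $\sigma$. All choices are made equivariantly. For a vertex in the axis, we use the value of $\tau$ along an adjacent edge of the axis.

First recolor a small ball $h(v)$ about each vertex $v$. By (2) and Lemma~\ref{L:recolor}, this does not change the equivariant homeomorphism type of $M(\tau)$.

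Next let $e$ be an edge that is not in the axis, and let $P$ be its part outside the interiors of the vertex handles. All points over $P$ are still standard. This needs checking only at an endpoint $p\in\partial h(v)$. Take a point $x$ over $p$. Before the recoloring, the link of $p$ was divided into at most three lunes. Now one hemisphere, cutting across all the lunes, has the color of $h(v)$. All the colors involved act as coordinate reflections on the chambers around a point that was standard over $v$. So the two conditions of \S\ref{S:gluing} hold at $x$. This is true whether or not the color of $h(v)$ acts in the same way as that of one of the lunes. Hence Lemma~\ref{L:recolor} lets us recolor a much smaller neighborhood $h(e)$ of $P$, which we remove from the vertex handles.

The remaining handles need no recoloring. For an edge in the axis, take a thin invariant tube between its vertex handles. For a triangle, take a thin collar of what is left of it, inside an adjacent tetrahedron. For a tetrahedron, take what is left of it.

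These handles, together with what is left of the eight cells of $C_\pm$, form an invariant simple ball structure on $\partial B$. A set of handles meets exactly when its simplices form a chain. The chain also meets the cells labeled by some special vertices exactly when its largest simplex lies in all of the corresponding disks $D_a$. So the nerve is $K^{(r+1)}$.

Let $\tau'$ be the new gluing data. Colors of intersecting cells commute. For two cells of $C_\pm$ this is (1). In every other case, both colors were values of $\tau$ next to a common point of $X$, and (2) applies.

\medskip

\noindent{\bf The lattice.} By Proposition~\ref{P:large}, $\partial Q_{r+1}$ has a simple ball structure with the same nerve. Coning cell by cell gives an equivariant homeomorphism $B\cong Q_{r+1}$ that matches the two structures. Here we use that $\iota$ acts linearly on each invariant cell.

Now each facet of $Q_{r+1}$ carries an involution of $Y$, and adjacent facets carry commuting involutions. These are the defining relations of the reflection group $W_{r+1}$ of $Q_{r+1}$, so $W_{r+1}$ acts on $Y$. Since the data are symmetric, the action extends to $G_{r+1}=W_{r+1}\rtimes\langle\iota\rangle$, which has finite index in $G$. The polyhedron $Q_{r+1}$ is a strict fundamental domain for $W_{r+1}$. Therefore
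\[ M(\tau)/\iota\;\cong\; M(\tau')/\iota\;\cong\; G_{r+1}\backslash(Y\times\HH^4). \]
This space is connected, so $G_{r+1}$ is transitive on $Y$. Let $\Gamma$ be the stabilizer of a point of $Y$. \qed

\section{Surfaces in mirrors} \label{S:surfaces}

We first fix a model for the target ball. Let $S^3_0$ be the double of the cube $[-9,9]^3$. On each copy of the cube, set
\[ g_0(x,y,z)=(|x|,|y|,z),\qquad \iota(x,y,z)=(y,x,-z). \]
Then $g_0$ is a symmetric folding of $S^3_0$ onto a $3$--ball, which we call $B^3$. The axis of $B^3$ ends at the two copies of the origin.

Around these two points, let $\delta_\pm\subset\partial B^3$ be the disks where $x,y,|z|\leq1$. They have coordinates $\xi=x-y$ and $z$. The walls of $g_0$ meet them in the segments $\xi=0$. Put $B=B^3\times[0,1]$ and $C_\pm=\delta_\pm\times[0,1]$. The three sets
\begin{equation} \label{E:walls}
\{\xi=0\},\qquad \{\xi\leq0,\ z=8t-4\},\qquad \{\xi\geq0,\ z=4-8t\}
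\end{equation}
divide each of $C_\pm$ into four cells, and make it a tetrahedral ball.

\begin{proposition} \label{P:surface}
Let $F\subset\RP^4$ be a closed, locally flat surface. There is a symmetric folding $f\colon M\to B$ and a homeomorphism $M/\iota\cong\RP^4$ such that the preimage $\widetilde F\subset M$ of $F$ has the following properties.
\begin{enumerate}
\item $\widetilde F$ is straight, except at finitely many points over the center of $C_+$. Near each of these, $f=(|x|,|y|,z,t)$ and
\[ \widetilde F=\{x=0,\ z=8t-4\}\cup\{y=0,\ z=4-8t\}. \]
\item The walls and $f(\widetilde F)$ meet the interiors of $C_\pm$ only in the sets \eqref{E:walls}.
\item Outside $C_\pm$, the walls and $f(\widetilde F)$ meet the axis in finitely many points.
\end{enumerate}
\end{proposition}

\subsection{Stacked surfaces}

Regard $S^3$ as the double of a cube $[-k,k]^3$. Let $\rho$ exchange the two copies, and let $\alpha(x)=\rho(-x)$. Thus $\rho$ is a reflection and $\alpha$ is the antipodal map. They generate a group $\Pi$ of order four. We obtain $\RP^4$ from $S^3\times[0,4m+4]$ by closing the bottom end by $\alpha$ and the top end by $\rho$.

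Let $F_1,\dots,F_m\subset S^3$ be compact surfaces with $\partial F_j=L_{j-1}\sqcup L_j$. Assume that $L_0$ is $\alpha$--invariant and $L_m=\emptyset$. They determine the \emph{stacked surface}
\[ \bigcup_{j=1}^{m}F_j\times\{4j\}\ \cup\ \bigcup_{j=0}^{m-1}L_j\times[4j,4j+4]\ \subset\ \RP^4 . \]

\begin{lemma} \label{L:stack}
Every closed, locally flat surface $F\subset\RP^4$ is carried to a stacked surface by a homeomorphism. We may assume that the images of the $L_j$ in $\RP^3=S^3/\alpha$ are pairwise disjoint, and that $L_j$ embeds in $\RP^3$ for $j\geq1$.
\end{lemma}

\begin{proof}
A locally flat surface in a $4$--manifold can be smoothed. Isotope $F$ so that it misses the top end, is vertical near the bottom end, and has $t$ as a Morse function.

For each level $t_0$ there is a vector field $v$ on $S^3$ such that $\partial_t+v$ is nowhere tangent to $F$ in that level. At a critical point this is automatic. At a regular point $v$ must avoid an affine line in a $3$--dimensional space, and a generic $v$ does so along a curve. Projection along $\partial_t+v$ is then injective on the level set and an immersion of $F$ along it. So it embeds the part of $F$ in a thin slab about $t_0$ into $S^3$.

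Cut the interval at regular values into finitely many such slabs, and concatenate their product structures. In the $j$th slab, $F$ is now the graph of a function on an embedded surface $F_j$. Triangulating and flattening these graphs gives a stacked surface.

For the last statement, move each $L_j$ with $j\geq1$ by a small generic isotopy, carrying $F_j$ and $F_{j+1}$ along with it.
\end{proof}

Each component of $L_j$ receives an integer framing from $F_{j+1}$ and, if $j\geq1$, another from $F_j$. These need not agree.

\subsection{Two models}

The first model contains a circle that turns exactly once. Summing with it will straighten a turn. The $2$--dimensional folding in its proof is an example of one of Thurston's balanced planar graphs \cite{KochTan}.

\begin{lemma} \label{L:turn}
There is a folding $h$ of $S^3$ and an unknotted circle $\lambda\subset S^3$ that turns at one point $o$, is straight elsewhere, and has an annulus as its band.
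\end{lemma}

\begin{proof}
Divide the boundary of a disk into consecutive arcs $a_1,\dots,a_4$. Take six copies $1,2,3,1',2',3'$ of the disk. Along $a_k$, glue $i$ to $\pi_k(i)'$, where
\[ \pi_1=\mathrm{id},\qquad \pi_2=(1\,2),\qquad \pi_3=(1\,2\,3),\qquad \pi_4=(1\,3). \]
Cyclically consecutive $\pi_k$ differ by a transposition. So over each of the four division points there is one vertex with four chambers and one vertex with two. We get a folding of a connected surface of Euler characteristic $6-12+8=2$.

Write $(k,i)$ for the edge of chamber $i$ over $a_k$. At a vertex with four chambers, opposite edges are those with the same $k$. The edges
\[ (3,2),\quad (3,3),\quad (4,3),\quad (4,1) \]
form an embedded loop. It goes straight through the $4$--valent vertex over $a_2\cap a_3$, the $2$--valent vertex over $a_3\cap a_4$, and the $4$--valent vertex over $a_4\cap a_1$. It turns at the $4$--valent vertex over $a_3\cap a_4$.

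Sum two copies of this sphere along a small arc in the edge $(1,1)$. The result is a folded sphere $\Sigma$, and exchanging the two copies is a reflection in a mirror. Close both ends of $\Sigma\times[0,1]$ by this reflection. This gives a folding of $S^3$. Let $\lambda$ be one copy of the loop in $\Sigma\times\{1/2\}$.
\end{proof}

The second model changes framings. In the first cube of $S^3_0$, let
\[ \gamma_u=\partial\big(\{0\}\times[-2,2]\times[2u,4]\big),\qquad -1\leq u\leq1 . \]
These circles are straight for $g_0$, and they lie in the mirror $x=0$. Let $\bar\gamma_u$ be the image of $\gamma_u$ in the $3$--sphere $S^3_0/\iota$.

\begin{lemma} \label{L:umbrella}
The circles $\bar\gamma_u$ form a locally flat isotopy of unknots. The band of $\gamma_1$ gives $\bar\gamma_1$ the framing $0$, and the band of $\gamma_{-1}$ gives $\bar\gamma_{-1}$ the framing $\pm1$.
\end{lemma}

\begin{proof}
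In the mirror $x=0$, the quotient map only identifies $z$ with $-z$ on the line $y=0$. So each $\bar\gamma_u$ is embedded. Local flatness needs checking only at the origin, when $u=0$. There the quotient has coordinates $x+y$ and $(x-y+iz)^2$. In these coordinates $\bar\gamma_u$ is the graph $y\mapsto(y,(2iu-y)^2)$, which depends smoothly on $u$.

The rectangle bounded by $\gamma_1$ embeds in the quotient. So $\bar\gamma_1$ is unknotted and has framing $0$. Let $\gamma'$ be a parallel copy of $\gamma_{-1}$ in its band. The framing of $\bar\gamma_{-1}$ is
\[ \lk(\gamma_{-1},\gamma')+\lk(\gamma_{-1},\iota\gamma'). \]
The first term is zero. The second is $\pm1$, because $\iota\gamma_{-1}$ crosses the rectangle bounded by $\gamma_{-1}$ exactly once, at $z=2$.
\end{proof}

\subsection{The construction}

\begin{proof}[Proof of Proposition~\ref{P:surface}]
Assume that $F$ is stacked as in Lemma~\ref{L:stack}, and let $L=\bigcup_j(L_j\cup\alpha L_j)$.

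\medskip

\noindent{\bf Step 1: making $L$ straight.} Fold each of the two cubes of $S^3$ onto $[0,1]^3$ by applying $\dist(\,\cdot\,,2\ZZ)$ to each coordinate. This is a $\Pi$--invariant folding of $S^3$.

Take $k$ large, and approximate $L/\alpha$ by a lattice link. After an $\alpha$--equivariant isotopy of $S^3$, we may assume that $L$ lies on the boundary of a union $V$ of unit cubes. Here $V$ is a disjoint union of solid tori. It avoids the edges of the large cube and runs through its faces without bending. Arrange that $L$ misses the vertices and crosses the edges orthogonally. Then $L$ is straight, except that it turns at edges where $\partial V$ is bent. Its bands are annuli in $\partial V$.

By general position, each turning point $p$ has trivial stabilizer in $\Pi$ and satisfies $\rho p\notin L$. Compose the folding $h$ of Lemma~\ref{L:turn} with a homeomorphism of the target ball, so that the germ of $(h,\lambda)$ at $o$ matches the germ at $p$. Sum with a copy of this model at each point of the orbit $\Pi p$.

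Each sum replaces a small ball by a ball, and a trivial arc of $L$, if there is one in the ball, by a trivial arc. So $S^3$, the action of $\Pi$ and the link $L$ are unchanged up to homeomorphism. We now have a $\Pi$--invariant folding $g$ of $S^3$ for which $L$ is straight and has annular bands.

The walls of $g$ and the set $g(L)$ are $1$--dimensional. So we can identify the target of $g$ with $B^3$ in such a way that $\delta_\pm$ miss both.

\medskip

\noindent{\bf Step 2: making the framings adjustable.} Take two copies of $S^3$, exchanged by $\iota$, and fold them by $g$ and $\iota g$. This is a symmetric folding with quotient $S^3$.

Let $p\in L$ lie on a single mirror, have trivial stabilizer in $\Pi$, and satisfy $\rho p\notin L$. Let $p_0=(0,1,4)\in S^3_0$, which lies on every $\gamma_u$. Compose $g_0$ with an equivariant homeomorphism of $B^3$, equal to the identity on $\delta_\pm$, so that the germ of $\gamma_u$ at $p_0$ matches the germ of $L$ at $p$. This is possible because the complement of $\delta_\pm$ in $\partial B^3$ is connected and $\iota$ acts freely on it.

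Sum the first copy of $S^3$ with $S^3_0$ at $p$ and $p_0$. Sum the second copy with the same $S^3_0$ at $\iota p$ and $\iota p_0$. Repeat with new copies of $S_0^3$ at the other points of $\Pi p$. In the quotient, we have taken connected sums with $S^3_0/\iota$, and $L$ has been summed with $\bar\gamma_u$. We may interchange the two sides of the mirror when making the sum, so we can choose the orientation of the summand. This lets us choose the sign in Lemma~\ref{L:umbrella}.

Do this at many points of each component of $L$, using both signs. We obtain a $\Pi$--invariant symmetric folding
\[ \tilde g\colon \widetilde S\to B^3,\qquad \widetilde S/\iota\cong S^3, \]
where $\Pi$ acts on the quotient as before. Its walls meet $\delta_\pm$ only in $\xi=0$.

Each $L_j$ is now part of an isotopy $L_j(u)$, with one parameter in $[-1,1]$ for each summand on $L_j$. We have $L_j(1,\dots,1)=L_j$. The isotopy extends to an ambient isotopy supported in those summands. Call $u$ a \emph{state} if all its entries are $\pm1$. For a state $u$, the preimage of $L_j(u)$ in $\widetilde S$ consists of two disjoint straight copies of the link, and their images under $\tilde g$ miss $\delta_\pm$.

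Changing one entry from $1$ to $-1$ changes the band framing of one component by the chosen sign. So if we have used enough summands, there are states $u_j^-$ and $u_j^+$ in which the band framings of $L_j$ are the framings given by $F_j$ and $F_{j+1}$, respectively. For $j=0$ we set $u_0^-=(1,\dots,1)$.

\medskip

\noindent{\bf Step 3: placing the surface.} Let $M$ be $\widetilde S\times[0,4m+4]$, with the ends closed by $\alpha$ and $\rho$. Give it the product folding $f\colon M\to B$. This is symmetric, and $M/\iota=\RP^4$.

Replace each $L_j\times[4j,4j+4]$ by the trace of $L_j(u)$, as $u$ moves from $u_j^-$ to $u_j^+$. Carry the surfaces $F_j$ along by the ambient isotopies. The new surface is the image of $F$ under a level preserving homeomorphism that is the identity at both ends. We again call it $F$.

We choose the path of parameters as follows. Let $\eta(s)$ be $4s-2$, truncated to $[-1,1]$. An entry that goes from $1$ to $-1$ equals $\eta(\dist(t,2\ZZ))$ on $[4j+1,4j+2]$. An entry that goes from $-1$ to $1$ is given by the same formula on $[4j+2,4j+3]$. Entries are constant at all other times.

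The preimages of the traces are straight, except at the points where $\gamma_0$ meets $\iota\gamma_0$. There they have the form given in (1). Their images meet $C_\pm$ only in \eqref{E:walls}. At $t=0$ the link $L_0$ is $\alpha$--invariant, so its trace continues straight through the closed end.

Now consider $F_j$. Along $\partial F_j$ its framing is the band framing. So we may isotope it, fixing its boundary, until it leaves the mirror containing each boundary component perpendicularly. By general position, we make it miss the triple points and the points over the ends of the axis of $B^3$. We also make it transverse to the mirrors, to their double curves and to the branch link of $\widetilde S\to S^3$, and make it meet the preimage of the axis in a finite set. Finally, we make it a product in collars of the double curves and mirrors that are invariant under the local reflections.

The preimage of $F_j$ in $\widetilde S$ is then orthogonal to the mirrors. Since $t=4j$ is a mirror of $f$, the preimage of the interior of $F_j\times\{4j\}$ is straight. Its image lies in $B^3\times\{0\}$ and meets the axis in a finite set.

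The walls of $f$ are the products of the walls of $\tilde g$ with $[0,1]$, together with part of $\partial B^3\times\{0,1\}$. So (2) and (3) hold. The only failure of (1) is that $\widetilde F$ turns along the preimages of the circles in $\partial F_j\times\{4j\}$. These occur in pairs $c,\iota c$, and all of them are disjoint.

\medskip

\noindent{\bf Step 4: removing the turns.} A small neighborhood of $c$ has the form $c\times[-1,1]^3$, with coordinates $(s,r,w,t)$. The mirrors are $r=0$, $t=0$, and $s=s_i$ for finitely many cyclically ordered points $s_i\in c$. There are at least two $s_i$, since $c$ passes through a summand. We choose the coordinates so that $f$ is invariant under the reflections in $r$ and $t$, and under the local reflection in each $s_i$. After choosing signs,
\[ \widetilde F=c\times\{w=0,\ rt=0,\ r\geq0,\ t\geq0\}. \]

Let $E=[0,1]\times[-1,1]\times[0,1]$, and let $\partial_0E\subset\partial E$ be the disk where $rt=0$. Over $J_i=[s_i,s_{i+1}]$ we have
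\[ f(s,r,w,t)=e_i(s,|r|,w,|t|) \]
for an embedding $e_i\colon J_i\times E\to B$. The preimage of $\partial B$ under $e_i$ is the $3$--ball
\[ \beta_i=(\partial J_i\times E)\cup(J_i\times\partial_0E). \]
Also, $e_{i-1}=e_i$ on $\{s_i\}\times E$.

Choose a homeomorphism $\hat e_i\colon J_i\times E\to B$ that agrees with $e_i$ on $\beta_i$ and on $J_i\times\frac12E$. To find one, first extend $e_i|_{\beta_i}$ to a homeomorphism of the boundary spheres. On both sides, the closure of the complement of $J_i\times\frac12E$ is a $4$--ball, by Newman's theorem. The map is now defined on the boundary of that ball, and we cone.

Identify the target of the folding $h$ of Lemma~\ref{L:turn} with $E$. Do this so that near $o$ we have $h=(|r|,w,|t|)$ and $\lambda$ is the corner above, and so that $h(\lambda)$ and the walls of $h$ lie in the interior of $\partial_0E$. This is possible because $h(\lambda)$ and the walls miss some disk in the boundary sphere. Define
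\[ c\times S^3\to B,\qquad (s,x)\mapsto\hat e_i(s,h(x))\quad\text{for }s\in J_i . \]

This map is a folding. Away from the slices $s=s_i$, it is locally a product with $h$. Near such a slice, the gluing data on the two sides agree, since all walls of $h$ lie in $\partial_0E$ and $f$ is symmetric in $s_i$. So the slice is a mirror. The surface $c\times\lambda$ turns along $c\times\{o\}$ and is straight elsewhere. Near $c\times\{o\}$, the folding and this surface agree with $f$ and $\widetilde F$ near $c$.

Sum $M$ with $c\times S^3$ along $c\times U$, where $U=\{t=0,\ |r|,|w|\leq\epsilon\}$, and join $\widetilde F$ to $c\times\lambda$. This is the product of $c$ with the $3$--dimensional sum of \S\ref{S:operations}, so the resulting surface is straight there. In each normal slice, a ball containing a trivial arc has been replaced by another such pair, because $\lambda$ is unknotted. So the pair $(M,\widetilde F)$ is unchanged up to a homeomorphism supported near $c$.

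Make the corresponding change at $\iota c$, so that the folding stays symmetric. The new walls and the new part of $f(\widetilde F)$ lie in the sets $e_i(\beta_i)$ and their images under $\iota$. These are close to $f(c)\cup\iota f(c)$, so they miss $C_\pm$ and the axis. After doing this for every pair $c,\iota c$, all three properties hold.
\end{proof}

\subsection{Proofs of Theorem~\ref{T:main} and Proposition~\ref{P:signature}}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Let $N$ be a closed, connected PL $4$--manifold. There is a cover $N\to\RP^4$, branched over a locally flat surface $F$, with local degree at most $2$. For nonorientable $N$ this is Theorem~\ref{T:covers}(2). For orientable $N$, apply Theorem~\ref{T:covers}(1), move the branch surface into an open hemisphere, and compose with $S^4\to\RP^4$.

Let $f\colon M\to B$ be given by Proposition~\ref{P:surface}, and form the fiber product
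\[ \widetilde N=N\times_{\RP^4}M . \]
The involution $\iota$ acts on the second factor, and $\widetilde N/\iota=N$. The projection $q\colon\widetilde N\to M$ is branched over $\widetilde F$, with local degree at most $2$. By Lemma~\ref{L:branched}, $f\circ q$ is locally a folding wherever $\widetilde F$ is straight.

Consider one of the remaining points. In the coordinates
\[ (x,\ z-8t+4)\qquad\text{and}\qquad(y,\ z+8t-4), \]
the map $f$ is the product of two folds of a plane onto a half-plane. The surface $\widetilde F$ is the union of the two factors. Take the product of the double covers of the two planes branched at their origins. By the proof of Lemma~\ref{L:branched}, its composition with $f$ is the map $\RR^4\to\RR^4/A_4$, and its deck group lies in $A_4$. Each local sheet of $q$ is a quotient of this cover, since the local group of the complement of $\widetilde F$ is $\ZZ^2$ and meridians act with order at most $2$. So $f\circ q$ is locally modeled on $\RR^4/H\to\RR^4/A_4$, with $H\leq A_4$.

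Therefore $\widetilde N=M(\tau)$ for symmetric gluing data $\tau$ on $B$. Its walls lie in the union of $f(\widetilde F)$ and the walls of $f$. By Proposition~\ref{P:surface}(2), $\tau$ is constant on the eight cells of $C_\pm$. The four involutions of each ball commute, since all local models over its center are of the form just described. Conditions (2) and (3) of Theorem~\ref{T:criterion} follow from parts (1) and (3) of Proposition~\ref{P:surface}. Hence $N=\widetilde N/\iota$ is PL homeomorphic to $\Gamma\backslash\HH^4$ for a finite index subgroup $\Gamma\leq G$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:signature}]
Since $N=\Gamma\backslash\HH^4$ has no boundary, $\Gamma$ contains no reflections. The set where $\Gamma$ acts freely is then connected. As $N$ is orientable, $\Gamma$ preserves orientation.

Choose a torsion-free normal subgroup $\Gamma_0\leq\Gamma$ of finite index. Put $M_0=\Gamma_0\backslash\HH^4$ and $D=\Gamma/\Gamma_0$. Then
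\[ \sign(N)=\frac1{|D|}\sum_{g\in D}\sign(g,M_0). \]
We evaluate the terms by the $G$--signature theorem \cite{AS}. The identity contributes zero, because the Pontryagin form of a hyperbolic metric vanishes. An element with no fixed points contributes zero.

Any other element lifts to an element of finite order in $W$, and so is an involution. Its contribution is the normal Euler number of its fixed surface. That surface is totally geodesic, so its normal connection is flat. Its normal Euler number is therefore zero.
\end{proof}

\end{document}
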